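# The Euler characteristic and Lefschetz forms of Quillen's conjecture are false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal A_p(G)$ be the poset of nontrivial elementary abelian $p$-subgroups of a finite group $G$. We construct a group with $O_2(G)=1$ for which the reduced Lefschetz character of $\mathcal A_2(G)$ is identically zero. For every prime $p$ we construct solvable groups with $O_p(G)=1$ and $\chi(\mathcal A_p(G))=1$. For $p=2$ there is such a group of order $42336$. We also show that every nonempty finite complex is, after suspension, a homotopy retract of $\mathcal A_p(G)$ for a solvable group $G$. This answers Thévenaz's wedge-of-spheres question for solvable groups in the negative.

## 1. Introduction

All groups are finite. Topological statements about a poset refer to its order complex. For $g\in G$ put

$$L_G(g)=1-\chi\big(\mathcal A_p(G)^g\big)=\sum_{i\ge -1}(-1)^{i+1}\operatorname{tr}\big(g\mid \widetilde H_i(\mathcal A_p(G);\mathbb Q)\big),\qquad e(G)=L_G(1).$$

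Up to a sign convention, $L_G$ is the character of Webb's generalized Steinberg module $\mathrm{St}_p(G)$ [We].

Quillen [Qu] proved that $\mathcal A_p(G)$ is contractible if $O_p(G)\neq1$, and conjectured the converse. The conjecture has three successively stronger forms.

- **(H)** If $O_p(G)=1$, then $\widetilde H_*(\mathcal A_p(G);\mathbb Q)\ne0$.
- **(L)** If $O_p(G)=1$, then $L_G\neq0$.
- **(E)** If $O_p(G)=1$, then $e(G)\ne0$.

Statement (E) is sometimes called the strong Quillen conjecture.

### Previous results

Statement (H) was proved for all groups and primes in a September 2026 preprint of OpenAI [OA]. That proof builds on work of Quillen, Aschbacher–Smith [AS], Piterman–Smith [PS], Díaz Ramos and Piterman [P2]. It produces nonzero homology but does not exclude cancellation between even and odd degrees.

Statement (L) is the one that Robinson's fixed-point method [R1] establishes when it applies. Aschbacher and Kleidman [AK] used that method for almost simple groups, and it is also used in [AS]. Nonvanishing of $\mathrm{St}_p(G)$ has consequences in modular representation theory [R2].

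Hawkes and Isaacs [HI] proved (E) for $p$-solvable groups with abelian Sylow $p$-subgroups. Piterman [P1] proved it for almost simple groups when $p\ge7$. He also proved it for groups with a self-centralizing normal subgroup of Lie type, apart from two families at $p=2$. To my knowledge, no counterexample to (E) or (L) was known.

A separate question, attributed to Thévenaz in [PW], asks whether $\mathcal A_p(G)$ is always homotopy equivalent to a wedge of spheres. Shareshian [Sh] and Minian–Piterman [MP] found nonsolvable counterexamples. For solvable groups, Pulkus and Welker [PW] reduced the question to upper intervals, and the fundamental group is known to be free [MP]. A proposed affirmative answer by Fumagalli [Fu] rested on a fibre theorem that Bornand [Bo] disproved, leaving the solvable case open.

### New results

**Theorem A.** *Let $p=2$. Let $V=\mathrm{PGL}_2(81)\rtimes C_2$ and $U=\mathrm{AGL}_1(169)\rtimes C_2$, where in each case $C_2$ acts by the field automorphism of order $2$. Let $G$ be the kernel of the homomorphism*
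$$V\times U\times U\times U\longrightarrow C_2$$
*given by the product of the four projections onto $C_2$. Then $O_2(G)=1$, and $L_G(g)=0$ for every $g\in G$.*

So (L) is false: the even and odd parts of $\widetilde H_*(\mathcal A_2(G);\mathbb Q)$ are isomorphic $\mathbb QG$-modules. The virtual module $\mathrm{St}_2(G)$ is also zero, since it is virtually projective [We] and hence determined by its character.

**Theorem B.** *Statement (E) is false for every prime $p$. There are groups $G$ with $O_p(G)=1$ and $e(G)=0$ of each of the following kinds.*

1. *For $p=2$, a solvable group of order $42336=2^5\cdot3^3\cdot7^2$.*
2. *For any three distinct primes $p,q,\ell$, a group $K\rtimes P$, where $K$ is an abelian $\{q,\ell\}$-group and $P$ is a $p$-group of class at most two.*
3. *For every $p$, a group whose generalized Fitting subgroup is a direct product of simple groups $\mathrm{PSL}_2(p^j)$. In particular, $O_{p'}(G)=1$.*

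Part 2 is sharp in two respects. The group $P$ cannot be abelian, by [HI], and $|G|$ cannot have only two prime divisors (Remark 4.3).

**Theorem C.** *Let $p\ne q$ be primes and let $\Gamma$ be a nonempty finite simplicial complex. There are an integer $n\geq1$ and a group $G=K\rtimes P$ with $O_p(G)=1$ such that the suspension $\Sigma^n\Gamma$ is a homotopy retract of $\mathcal A_p(G)$. Here $K$ is an elementary abelian $q$-group and $P$ is a $p$-group of class at most two.*

Hence every finite abelian group is a direct summand of some $\widetilde H_i(\mathcal A_p(G);\mathbb Z)$ with $G$ solvable. Taking $\Gamma=\mathbb{RP}^2$ gives, for every $p$, a solvable group for which $\mathcal A_p(G)$ is not homotopy equivalent to a wedge of spheres.

The proofs use neither a computer nor the classification of finite simple groups.

### Method

Our count resembles one in Díaz Ramos's treatment [DR] of the groups $K\rtimes\mathbb F_p^r$, with $K$ a $p'$-group. He builds top-dimensional cycles from weights on the Sylow subgroups, with one linear equation for each conjugate of $r$ chosen hyperplanes. If the $i$th hyperplane lies in $N_i$ Sylow subgroups, the relative excess of unknowns over equations is $1-\sum 1/N_i$. Thus each hyperplane contributes one number to an additive count, and the top rank dominates when the $N_i$ are large.

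We use a similar dominance in Lemma 4.1. Our count is of Euler characteristics. To a normal subgroup of index $p$ in a group $G_i$ we attach a number $s_i$, its *slope*. The diagonal subgroup $G$ of index $p$ in $\prod G_i$ then satisfies

$$e(G)=\Big(1-\sum s_i\Big)\prod e(G_i).$$

For $K\rtimes C_p$ with $N>1$ Sylow $p$-subgroups, the slope is $(1-1/N)^{-1}$, the reciprocal of Díaz Ramos's excess. For other groups the slope can be negative, and then the factor $1-\sum s_i$ can be made zero.

For Theorem C we take the explicit octahedral cycle of [DR, §5] and extend it over a join with $\Gamma$.

## 2. Slopes add

Fix $p$ and put $\mathcal E(G)=\mathcal A_p(G)\cup\{1\}$. Let $\alpha$ be an automorphism of $G$. For an $\alpha$-invariant subgroup $H$, let $\mathcal E_\alpha(H)$ be the poset of $\alpha$-invariant members of $\mathcal E(H)$.

Let $\mu_\alpha(E)$ be the Möbius function of the interval $[1,E]$ of $\mathcal E_\alpha(G)$. It is the unique function such that, for all $B\in\mathcal E_\alpha(G)$,

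$$\sum_{E\in\mathcal E_\alpha(B)}\mu_\alpha(E)=\begin{cases}1&B=1,\\0&B\ne1.\end{cases}\tag{1}$$

By Hall's formula for the Möbius function as an alternating count of chains,

$$e_\alpha(H):=\sum_{E\in\mathcal E_\alpha(H)}\mu_\alpha(E)=1-\chi\big(\mathcal A_p(H)^\alpha\big).$$

A subscript $g\in G$ denotes conjugation by $g$, so $L_G(g)=e_g(G)$. We omit the subscript when $\alpha=1$. In that case $\mu(E)=(-1)^rp^{r(r-1)/2}$ for $E$ of rank $r$.

The first lemma is standard. The second is a numerical form of the decompositions over a normal subgroup studied in [SW] and [PS].

**Lemma 2.1.** *If $p$ divides the order of $g$, then $L_G(g)=0$.*

*Proof.* Let $x\in\langle g\rangle$ have order $p$. The order-preserving maps
$$E\ \ge\ C_E(x)\ \le\ C_E(x)\langle x\rangle\ \ge\ \langle x\rangle$$
contract $\mathcal A_p(G)^g$. ∎

**Lemma 2.2.** *If $N\trianglelefteq G$ and $g\in N$, then*
$$e_g(G)=\sum_{\substack{E\in\mathcal E(C_G(g))\\ E\cap N=1}}\mu(E)\,e_g(C_N(E)).$$

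*Proof.* The right side is the sum of $\mu(E)\mu_g(F)$ over the pairs $(E,F)$ with $E$ as displayed and $F\in\mathcal E_g(C_N(E))$. For each pair, $EF\in\mathcal E_g(G)$. Let $f(B)$ be the contribution of the pairs with $EF=B$. For $B\in\mathcal E_g(G)$ we have

$$\sum_{B'\in\mathcal E_g(B)}f(B')=e_g(B\cap N)\sum_{\substack{E\le C_B(g)\\E\cap N=1}}\mu(E).$$

If $B\cap N\neq1$, this is zero by (1). If $B\cap N=1$, then $[B,g]\le B\cap N=1$, and the expression equals $e(B)$. So $f$ satisfies (1), and therefore $f=\mu_g$. ∎

A *marked group* is a group $G$ with a homomorphism $\phi\colon G\to(\mathbb F_p,+)$. If $\phi\alpha=\phi$, put

$$d_\alpha(G)=e_\alpha(G)-e_\alpha(\ker\phi)=\sum_{\substack{E\in\mathcal E_\alpha(G)\\ \phi(E)\neq0}}\mu_\alpha(E).$$

We mark subgroups by restriction, and direct products by the sum of the markings. A group $H\rtimes\langle\sigma\rangle$ with $\sigma$ of order $p$ is marked by $\phi(H)=0$ and $\phi(\sigma)=1$.

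**Corollary 2.3.** *Let $G=H\rtimes\langle\sigma\rangle$ with $\sigma$ of order $p$, and put $C=C_H(\sigma)$. If all complements to $H$ are conjugate, then*
$$d_g(G)=-\big(\operatorname{Ind}_C^HL_C\big)(g)\qquad(g\in H).$$
*In particular, $d(G)=-|H:C|\,e(C)$.*

*Proof.* By Lemma 2.2, $d_g(G)=-\sum_E L_{C_H(E)}(g)$, summed over the complements $E$ centralized by $g$. Since $N_H(\langle\sigma\rangle)=C$, the complements are indexed by $H/C$. So the sum is the induced character. ∎

**Lemma 2.4 (Leibniz rule).** *Let $G=G_1\times G_2$ be a product of marked groups. Let $\alpha=\alpha_1\times\alpha_2$, where $\alpha_i$ preserves the marking of $G_i$. Then*
$$e_\alpha(G)=e_{\alpha_1}(G_1)\,e_{\alpha_2}(G_2),$$
$$d_\alpha(G)=d_{\alpha_1}(G_1)\,e_{\alpha_2}(G_2)+e_{\alpha_1}(G_1)\,d_{\alpha_2}(G_2).$$

*Proof.* Suppose first that both $G_i$ are elementary abelian $p$-groups. If one is trivial, the identities hold because $e(1)=1$ and $d(1)=0$. Otherwise $G_1$, $G_2$, $G$ and $\ker\phi$ are all nontrivial, and both sides of both identities vanish by (1).

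In general, fix one of the two identities. For $\alpha_i$-invariant subgroups $H_i\le G_i$, let $\delta(H_1,H_2)$ be the difference of its two sides for $H_1\times H_2$. Sort the members of $\mathcal E_\alpha(H_1\times H_2)$ by their two projections. This gives

$$\delta(H_1,H_2)=\sum_{E_1\in\mathcal E_{\alpha_1}(H_1)}\ \sum_{E_2\in\mathcal E_{\alpha_2}(H_2)}f(E_1,E_2)$$

for a function $f$ that does not depend on $H_1,H_2$. We have shown that $\delta$ vanishes on pairs of elementary abelian $p$-subgroups. Induction on $|E_1||E_2|$ gives $f=0$, so $\delta(G_1,G_2)=0$. ∎

**Definition.** A marked group $G$ has *slope* $s\in\mathbb Q$ if $d(G)=s\,e(G)$. It has *uniform slope* $s$ if $d_g(G)=s\,e_g(G)$ for every $p'$-element $g\in G$.

**Proposition 2.5.** *Let $G_1,\dots,G_m$ be marked groups with $O_p(G_i)=1$ and with slopes $s_i$ satisfying $\sum s_i=1$. Let $G$ be the kernel of the marking of $\widehat G=\prod G_i$. Then $O_p(G)=1$ and $e(G)=0$. If all the slopes are uniform, then $L_G=0$.*

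*Proof.* Since $G\trianglelefteq\widehat G$, we have $O_p(G)\le O_p(\widehat G)=1$. Let $g=(g_i)$ be the identity, or any $p'$-element of $G$ in the uniform case. Lemma 2.4 and induction on $m$ give

$$e_g(G)=e_g(\widehat G)-d_g(\widehat G)=\Big(1-\sum_i s_i\Big)\prod_i e_{g_i}(G_i)=0.$$

Elements of order divisible by $p$ are covered by Lemma 2.1. ∎

**Field automorphisms.** Let $r$ be a prime power and let $\mathbf H$ be $\mathrm{AGL}_1$ or $\mathrm{PGL}_2$. Put $H=\mathbf H(\mathbb F_{r^p})$, and let $\sigma$ be induced by the Frobenius map $F$ that raises entries to the $r$th power. Then Corollary 2.3 applies, with $C=\mathbf H(\mathbb F_r)$.

Indeed, suppose $h\in H$ and $(h\sigma)^p=1$. The algebraic group $\mathbf H$ is connected, so by Lang's theorem $h=x^{-1}F(x)$ for some $x\in\mathbf H(\overline{\mathbb F}_r)$. Then
$$1=hF(h)\cdots F^{p-1}(h)=x^{-1}F^p(x).$$
So $x\in H$ and $h\sigma=x^{-1}\sigma x$.

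## 3. Proof of Theorem A

In this section $p=2$. For an odd prime power $r$, put

$$U_r=\mathrm{AGL}_1(r^2)\rtimes\langle\sigma\rangle,\qquad V_r=\mathrm{PGL}_2(r^2)\rtimes\langle\sigma\rangle,$$

with $\sigma$ as above. All elements of odd order lie in the kernel of the marking. We use the formula

$$(\operatorname{Ind}_C^H\psi)(g)=|C_H(g)|\sum_c\frac{\psi(c)}{|C_C(c)|},\tag{2}$$

where $c$ runs over representatives of the classes of $C$ contained in the $H$-class of $g$.

**Lemma 3.1.** *The group $U_r$ has uniform slope $r/(r-1)$.*

*Proof.* Let $k$ be an odd prime power. The poset $\mathcal A_2(\mathrm{AGL}_1(k))$ consists of the $k$ subgroups generated by the reflections $x\mapsto2c-x$. It is equivariantly isomorphic to the discrete set $\mathbb F_k$. So $L_{\mathrm{AGL}_1(k)}$ equals $1-k$ at the identity, $1$ on the nontrivial translations, and $0$ elsewhere. The nontrivial translations form one class, with centralizer of order $k$.

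Take $H=\mathrm{AGL}_1(r^2)$ and $C=\mathrm{AGL}_1(r)$. By (2), $\operatorname{Ind}_C^HL_C$ equals $r(r+1)(1-r)=r(1-r^2)$ at the identity, $r$ on the nontrivial translations, and $0$ elsewhere. Hence it equals $rL_H$. For $g\in H$, Corollary 2.3 gives
$$d_g(U_r)=-rL_H(g),\qquad e_g(U_r)=(1-r)L_H(g).\qquad∎$$

Now let $k\geq 9$ be a power of $3$. Let $\theta_k$ be the class function on $\mathrm{PGL}_2(k)$ that equals $k^2-1$ at the identity, $-1$ on the elements of order $3$, and $0$ elsewhere.

**Lemma 3.2.** $L_{\mathrm{PGL}_2(k)}=\dfrac{k-3}{3}\,\theta_k$.

*Proof.* Put $H=\mathrm{PGL}_2(k)$, of order $k(k^2-1)$. We use the following standard facts.

- The elements of order $3$ are the nontrivial unipotent elements. They form one class, with centralizer of order $k$.
- Every other element has order prime to $3$. If its order exceeds $2$, its centralizer is cyclic of order $k-1$ or $k+1$.
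- There are two classes of involutions, with dihedral centralizers of orders $2(k-1)$ and $2(k+1)$. In particular, $H$ has $k^2$ involutions and has $2$-rank two.

By Lemma 2.1 it suffices to consider elements of odd order.

*The identity.* A dihedral group of order $2m$, with $m\ge4$ even, has $m$ noncentral involutions. So each class of involutions supplies the first entry of $|H|/2$ ordered pairs of distinct commuting involutions. Hence $H$ has $|H|/6$ four-groups, and
$$L_H(1)=1-k^2+2\cdot\frac{k(k^2-1)}6=\frac{k-3}3\,(k^2-1).$$

*An element $g\ne1$ of order prime to $6$.* Such an element centralizes every member of $\mathcal A_2(H)$ that it normalizes. Its centralizer is cyclic of even order. So the fixed poset is a single point, and $L_H(g)=0$.

*The element $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.* It centralizes no involution. So its fixed poset is the discrete set of four-groups that it normalizes.

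An involution $\tau$ lies in such a four-group if and only if $\tau u$ has order $3$, because both conditions say that $\langle\tau,u\rangle\cong A_4$. The four-group is then determined by $\tau$.

Represent $\tau$ by an invertible matrix $\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)$. Then $\tau u\neq 1$ has trace $c$ and determinant $-a^2-bc$. It is unipotent in $H$ exactly when
$$c^2=-4(a^2+bc).$$
This forces $c\neq0$, so we scale to $c=1$. Then $a$ is arbitrary and determines $b$. There are thus $k$ such involutions and $k/3$ such four-groups. Hence $L_H(u)=1-k/3$. ∎

**Lemma 3.3.** *If $r\ge9$ is a power of $3$, then $V_r$ has uniform slope $-\dfrac{r(r-3)}{3(r-1)}$.*

*Proof.* Take $H=\mathrm{PGL}_2(r^2)$ and $C=\mathrm{PGL}_2(r)$, so that $|H:C|=r(r^2+1)$. By (2), $\operatorname{Ind}_C^H\theta_r$ equals $r(r^4-1)$ at the identity, $-r$ on the elements of order $3$, and $0$ elsewhere. Hence it equals $r\theta_{r^2}$. For $g\in H$, Corollary 2.3 and Lemma 3.2 give

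$$d_g(V_r)=-\frac{r(r-3)}3\,\theta_{r^2}(g),$$
$$e_g(V_r)=\frac{(r^2-3)-r(r-3)}3\,\theta_{r^2}(g)=(r-1)\,\theta_{r^2}(g).\qquad∎$$

*Proof of Theorem A.* The group $V=V_9$ is almost simple. In $U=U_{13}$ the translations form a self-centralizing normal subgroup of odd order. So $O_2(V)=O_2(U)=1$.

By Lemmas 3.3 and 3.1, the uniform slopes of $V$ and $U$ are $-9/4$ and $13/12$. Since
$$-\frac94+3\cdot\frac{13}{12}=1,$$
Proposition 2.5 applies. ∎

## 4. Proof of Theorem B

### The group of order 42336

Let $K=\mathbb F_3^3\oplus\mathbb F_7^2$, with coordinates $x_1,\dots,x_5$. Let $A\cong C_2^4$ be the group of sign changes $x_i\mapsto\epsilon_ix_i$ with $\epsilon_1\epsilon_2\epsilon_3=1$. Let $t$ exchange $x_1$ with $x_2$ and $x_4$ with $x_5$. Put
$$P=A\langle t\rangle,\qquad H=K\rtimes A,\qquad G=K\rtimes P.$$
Then $|G|=1323\cdot32=42336$. Also $O_2(G)=1$, because $P$ acts faithfully on $K$.

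We have $H=X\times D_{14}\times D_{14}$, where $X=\mathbb F_3^3\rtimes C_2^2$ and $D_{14}$ is dihedral of order $14$. The group $X$ has $27$ involutions and $27$ four-groups. By Lemma 2.4,
$$e(H)=(1-27+2\cdot27)(1-7)^2=1008.$$

Every involution of $G\setminus H$ is conjugate to one in $P$. Such an involution has the form $at$ with $a\in C_A(t)=[A,t]$, so it is conjugate to $t$. Moreover,
$$C_H(t)=\{(x,x,y,w,w)\}\rtimes\{(\epsilon,\epsilon,1,\eta,\eta)\}\cong S_3\times C_3\times D_{14}.$$
This subgroup has index $84$ in $H$, and $e(C_H(t))=(1-3)(1-7)=12$. Corollary 2.3 gives
$$e(G)=1008-84\cdot12=0.$$
This proves part 1.

As a check, each $E\in\mathcal E(P)$ is the image of exactly $|K:C_K(E)|$ members of $\mathcal E(G)$. Counting in this way, $G$ has $1875$, $20089$, $15372$ and $1323$ elementary abelian $2$-subgroups of ranks $1,2,3,4$ respectively, and
$$1-1875+2\cdot20089-8\cdot15372+64\cdot1323=0.$$

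### Negative slopes at every prime

Now let $p$ be arbitrary. Let $A=\mathbb F_p^2\oplus\mathbb F_p^2$, and let $t$ be the automorphism $(x,y)\mapsto(x,x+y)$. The group $P_0=A\rtimes\langle t\rangle$ has order $p^5$ and class two.

For a group $Y$, let $W(Y)=Y^{P_0}\rtimes P_0$ be the regular wreath product. Mark it by the projection onto $P_0/A\cong\mathbb F_p$.

**Lemma 4.1.** *Put $\varepsilon=e(Y)/|Y|$. If $\varepsilon\ne0$ and $|\varepsilon|$ is sufficiently small in terms of $p$, then $W(Y)$ has negative slope and $O_p(W(Y))=1$.*

*Proof.* Write $W=W(Y)$ and $N=Y^{P_0}$, with action $({}^xf)(u)=f(x^{-1}u)$. Fix $E\in\mathcal E(P_0)$.

All complements to $N$ in $NE$ are conjugate under $N$. To see this, write a complement as $\{f_xx:x\in E\}$, where $f_{xy}=f_x\cdot{}^xf_y$. Define $h\in N$ by $h(xu)=f_x(xu)$, for $x\in E$ and $u$ in a fixed set of representatives of the cosets $Eu$. For $x,y\in E$ we then have
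$$h(xyu)\,h(yu)^{-1}=f_{xy}(xyu)\,f_y(yu)^{-1}=f_x(xyu).$$
So $f_xx=hxh^{-1}$.

We have $C_N(E)\cong Y^{|P_0:E|}$, and there are $|N:C_N(E)|$ complements. Apply Lemma 2.2, with $g=1$, to $W$ and to $NA$. Since $e$ is multiplicative, we obtain

$$\frac{e(W)}{|N|}=\sum_{E\in\mathcal E(P_0)}\mu(E)\,\varepsilon^{|P_0:E|},\qquad \frac{d(W)}{|N|}=\sum_{\substack{E\in\mathcal E(P_0)\\E\not\le A}}\mu(E)\,\varepsilon^{|P_0:E|}.$$

If $E\not\le A$, then $E\cap A\le C_A(t)\cong\mathbb F_p^2$, so $E$ has rank at most three. Rank three is attained by $C_A(t)\times\langle t\rangle$. Let $\nu\geq1$ be the number of such subgroups of rank three. The only member of $\mathcal E(P_0)$ of rank four is $A$. Thus, with implied constants depending only on $p$,

$$\frac{e(W)}{|N|}=p^6\varepsilon^p+O(|\varepsilon|^{p^2}),\qquad \frac{d(W)}{|N|}=-\nu p^3\varepsilon^{p^2}+O(|\varepsilon|^{p^3}).$$

For small $\varepsilon\neq0$ it follows that $e(W)\ne0$. Then $\mathcal A_p(W)$ is not contractible, so $O_p(W)=1$. The slope is
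$$\frac{d(W)}{e(W)}=-\nu p^{-3}\varepsilon^{p^2-p}\,\big(1+O(|\varepsilon|)\big).$$
It is negative because $p^2-p$ is even. ∎

**Lemma 4.2.** *Let $s<0$ be rational and let $n_1,n_2>1$ be coprime integers. There are positive integers $a,b,c$ with*
$$a\,\frac{n_1}{n_1-1}+b\,\frac{n_2}{n_2-1}+cs=1.$$

*Proof.* Choose $c$ so that $1-cs$ is an integer greater than $n_1n_2$. Then $1-cs=a'n_1+b'n_2$ for some positive integers $a',b'$. Take $a=a'(n_1-1)$ and $b=b'(n_2-1)$. ∎

*Proof of part 2.* For a prime power $n\equiv1\pmod p$, let $F_n=\mathbb F_n\rtimes C_p\le\mathrm{AGL}_1(n)$. Then $O_p(F_n)=1$, $e(F_n)=1-n$ and $d(F_n)=-n$. So $F_n$ has slope $n/(n-1)$.

Take $n_1=q^{p-1}$ and $n_2=\ell^{p-1}$. Let $Y$ be a large elementary abelian $q$-group. Then $\varepsilon=1/|Y|$, so $W(Y)$ has negative slope by Lemma 4.1.

By Lemma 4.2 and Proposition 2.5, for suitable $a,b,c$ the kernel $G$ of the marking of
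$$F_{n_1}^{\,a}\times F_{n_2}^{\,b}\times W(Y)^c$$
satisfies $O_p(G)=1$ and $e(G)=0$. It is the semidirect product of an abelian $\{q,\ell\}$-group with a subgroup of $C_p^{a+b}\times P_0^c$. ∎

*Proof of part 3.* Let $k$ be a power of $p$. The $k+1$ Sylow $p$-subgroups of $\mathrm{PGL}_2(k)$ are elementary abelian and meet pairwise trivially. So $e(\mathrm{PGL}_2(k))=-k$. For $Y=\mathrm{PGL}_2(k)$ we get $\varepsilon=-1/(k^2-1)$. Fix a large $k$, so that Lemma 4.1 applies to $W(Y)$.

For a power $r$ of $p$, let $M_r=\mathrm{PGL}_2(r^p)\rtimes\langle\sigma\rangle$ be the extension by the field automorphism of order $p$. This group is almost simple. Put
$$n(r)=\frac{r^{2p}-1}{r^2-1}.$$
Corollary 2.3 gives $d(M_r)=r^pn(r)$ and $e(M_r)=r^p(n(r)-1)$. So $M_r$ has slope $n(r)/(n(r)-1)$.

The integer $n(p)$ divides $p^{2p}-1$, while $n(p^p)\equiv p\pmod{p^{2p}-1}$. Hence $n(p)$ and $n(p^p)$ are coprime. By Lemma 4.2 and Proposition 2.5, for suitable $a,b,c$ the kernel $G$ of the marking of
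$$M_p^{\,a}\times M_{p^p}^{\,b}\times W(Y)^c$$
satisfies $O_p(G)=1$ and $e(G)=0$.

Let $S$ be the product of the subgroups $\mathrm{PSL}_2$ of all the copies of $\mathrm{PGL}_2$ in this group. It is a normal direct product of nonabelian simple groups with trivial centralizer. It lies in $G$ because it is perfect. So $F^*(G)=S$. ∎

**Remark 4.3.** Suppose that $|G|=p^aq^b$ and $O_p(G)=1$. By Burnside's theorem $G$ is solvable, so its Fitting subgroup $Q=O_q(G)$ contains its own centralizer. A $p$-subgroup normalized by $Q$ commutes with $Q$, and is therefore trivial. So $Q$ has no fixed point on $\mathcal A_p(G)$, and $e(G)\equiv1\pmod q$. A counterexample to (E) therefore needs at least three primes.

## 5. Proof of Theorem C

We use one result of Quillen.

**Theorem** ([Qu, Theorem 11.2]). *If an elementary abelian $p$-group $B$ of rank $r$ acts on a solvable $p'$-group $K$, then $\mathcal A_p(K\rtimes B)$ is $(r-2)$-connected.*

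Theorem C is trivial when $\Gamma$ is a point. Otherwise replace $\Gamma$ by its barycentric subdivision, with vertex set $\{1,\dots,m\}$. Then the faces of $\Gamma$ are exactly the sets of pairwise adjacent vertices, and
$$J=\{(i,j): i<j,\ \{i,j\}\notin\Gamma\}$$
is nonempty. Put $n=|J|$ and fix a total order on $J$.

Let $I$ be a totally ordered finite set. For a subspace $D\le\mathbb F_p^I$, define its set of *pivots* by
$$\operatorname{piv}(D)=\{\min\operatorname{supp}(x):0\ne x\in D\}.$$
This map preserves inclusion, and $|\operatorname{piv}(D)|=\dim D$ by row reduction. It is the usual retraction of the building of $\mathbb F_p^I$ onto an apartment.

### Step 1. The group

We use a version of the Baer–Mekler construction of a class-two group from a graph. Let $P=\mathbb F_p^m\times\mathbb F_p^J$, with multiplication
$$(x,z)(x',z')=\big(x+x',\ z+z'+\beta(x,x')\big),\qquad \beta(x,x')_{(i,j)}=x_ix'_j.$$
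Since $\beta$ is bilinear, $P$ is a group of class at most two, and $Z=0\times\mathbb F_p^J$ is central. Two elements $(x,z)$ and $(x',z')$ commute exactly when

$$x_ix_j'=x_i'x_j\quad\text{for all }(i,j)\in J.\tag{3}$$

For a face $\tau$ of $\Gamma$, possibly empty, put
$$B_\tau=\{(x,z):\operatorname{supp}(x)\subseteq\tau\}.$$
The form $\beta$ vanishes on pairs of vectors supported in $\tau$. So $B_\tau$ is elementary abelian of rank $n+|\tau|$.

*If $E\le P$ is abelian, then $\operatorname{piv}(EZ/Z)$ is a face of $\Gamma$.* Indeed, let $i<j$ be pivots, witnessed by vectors $x$ and $x'$. Then $x_ix'_j\neq0$ and $x'_i=0$. By (3), $(i,j)\notin J$.

Let $\mathbb F$ be a finite field of characteristic $q$ containing a primitive $p$th root of unity $\omega$. For $\iota\in J$, let $K_\iota$ be the $\mathbb FP$-module induced from the character $z\mapsto\omega^{z_\iota}$ of $Z$. Put
$$K=\bigoplus_{\iota\in J}K_\iota,\qquad G=K\rtimes P.$$
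The group $Z$ acts faithfully on $K$, and elements of $P\setminus Z$ permute the coordinate lines nontrivially. So $P$ acts faithfully and $O_p(G)=1$.

### Step 2. A map to the suspension

Let $S$ be the poset of nonempty proper subsets of $J$, with two incomparable elements $+$ and $-$ placed above all of them. It is an $(n-1)$-sphere, with hemispheres $S_{\le+}$ and $S_{\le-}$.

Form a poset $T$ by placing the nonempty faces of $\Gamma$, ordered by inclusion, above all of $S$. Its order complex is the join $S*\Gamma\cong\Sigma^n\Gamma$.

For $E\in\mathcal A_p(G)$, let $\bar E\cong E$ be its image in $P$. Define $\rho\colon\mathcal A_p(G)\to T$ by

$$\rho(E)=\begin{cases}\operatorname{piv}(\bar E)\subsetneq J&\text{if }\bar E<Z,\\ +&\text{if }E=Z,\\ -&\text{if }\bar E=Z\text{ and }E\ne Z,\\ \operatorname{piv}(\bar EZ/Z)\in\Gamma&\text{if }\bar E\not\le Z.\end{cases}$$

The last case is well defined by Step 1. The map $\rho$ preserves order, because pivots preserve inclusion and $E<E'$ implies $\bar E<\bar E'$.

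Put $X_\tau=\mathcal A_p(KB_\tau)$. Then $\rho$ maps $X_\tau$ into the subcomplex $S*\tau$. In particular, it maps $X_\emptyset$ into $S$.

### Step 3. The octahedral sphere

This is the cycle of [DR, §5]. Let $(a_\iota)_{\iota\in J}$ be the standard basis of $Z$. The element $a_\iota$ acts as the scalar $\omega$ on $K_\iota$ and trivially on the other summands. Hence
$$KZ=\prod_{\iota\in J}\big(K_\iota\rtimes\langle a_\iota\rangle\big).$$
For each $\iota$, choose a $K_\iota$-conjugate $a'_\iota\ne a_\iota$ of $a_\iota$. The subgroups
$$\langle y_\iota:\iota\in I\rangle,\qquad\emptyset\ne I\subseteq J,\quad y_\iota\in\{a_\iota,a'_\iota\},$$
form a subposet $O\subseteq X_\emptyset$. It is the face poset of a join of $n$ zero-spheres, so it is an $(n-1)$-sphere.

The map $\rho$ sends the closed facet $O_{\le Z}$ isomorphically onto the hemisphere $S_{\le+}$. It sends every other facet into $S_{\le-}$. So $\rho|_O\colon O\to S$ has degree $\pm1$, and for $n=1$ it is a bijection. In either case it is a homotopy equivalence.

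A homotopy inverse gives a continuous map $f\colon S\to X_\emptyset$, together with a homotopy within $S$ from $\rho f$ to the identity.

### Step 4. Extension over the join

This step uses connectivity in the same way as the wedge decomposition of [PW]. The space $S*\Gamma$ is obtained from $S$ by attaching one ball $S*\tau$ for each nonempty face $\tau$. The ball is attached along its boundary $S*\partial\tau$, a sphere of dimension $n+|\tau|-2$.

We extend $f$ and the homotopy over these balls by induction on $|\tau|$. We require that $f(S*\tau)\subseteq X_\tau$, and that the homotopy on $S*\tau$ stays in $S*\tau$.

By induction, $f$ maps $S*\partial\tau$ into $X_\tau$. By Quillen's theorem, $X_\tau$ is $(n+|\tau|-2)$-connected. So $f$ extends to a map $S*\tau\to X_\tau$.

By Step 2, $\rho f$ maps the ball $S*\tau$ to itself. The homotopy from $\rho f$ to the identity is now prescribed on the boundary of $(S*\tau)\times[0,1]$, with values in $S*\tau$. It extends over the interior because $S*\tau$ is contractible.

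We obtain a map $f\colon\Sigma^n\Gamma\to\mathcal A_p(G)$ with $\rho f\simeq\mathrm{id}$. This proves Theorem C. ∎

## 6. What remains open

Theorem A uses $p=2$ and a nonsolvable group. We do not decide (L) for odd primes, or for solvable groups. None of our examples is almost simple, so Piterman's conjecture that (E) holds for almost simple groups [P1, Conjecture 6.1] is unaffected.

## References

[AK] M. Aschbacher and P. B. Kleidman, *On a conjecture of Quillen and a lemma of Robinson*, Arch. Math. 55 (1990), 209–217.

[AS] M. Aschbacher and S. D. Smith, *On Quillen's conjecture for the p-groups complex*, Ann. of Math. 137 (1993), 473–529.

[Bo] D. Bornand, *Counterexamples to a fiber theorem*, J. Algebra (2009).

[DR] A. Díaz Ramos, *On Quillen's conjecture for p-solvable groups*, J. Algebra (2018); arXiv:1604.01922.

[Fu] F. Fumagalli, *On the homotopy type of the Quillen complex of solvable groups*, J. Algebra 283 (2005), 639–654.

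[HI] T. Hawkes and I. M. Isaacs, *On the poset of p-subgroups of a p-solvable group*, J. London Math. Soc. (2) 38 (1988), 77–86.

[MP] E. G. Minian and K. I. Piterman, *The fundamental group of the p-subgroup complex*, arXiv:1903.03549.

[OA] OpenAI, *Rational homology and Quillen's conjecture*, preprint, 24 September 2026, github.com/openai/math.

[P1] K. I. Piterman, *Spherical p-group complexes arising from finite groups of Lie type*, arXiv:2403.07489.

[P2] K. I. Piterman, *Components in characteristic p and Quillen's conjecture*, arXiv:2607.27500.

[PS] K. I. Piterman and S. D. Smith, *Some results on Quillen's conjecture via equivalent-poset techniques*, J. Comb. Algebra, doi:10.4171/JCA/95; arXiv:2204.13055.

[PW] J. Pulkus and V. Welker, *On the homotopy type of the p-subgroup complex for finite solvable groups*, J. Austral. Math. Soc. Ser. A 69 (2000), 212–228.

[Qu] D. Quillen, *Homotopy properties of the poset of nontrivial p-subgroups of a group*, Adv. Math. 28 (1978), 101–128.

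[R1] G. R. Robinson, *Some remarks on permutation modules*, J. Algebra 118 (1988), 46–62.

[R2] G. R. Robinson, *Lower bounds on the maximum dimension of a simple module in characteristic p*, arXiv:2008.03490.

[Sh] J. Shareshian, *Hypergraph matching complexes and Quillen complexes of symmetric groups*, J. Combin. Theory Ser. A 106 (2004), 299–314.

[SW] Y. Segev and P. Webb, *Extensions of G-posets and Quillen's complex*, J. Austral. Math. Soc. Ser. A 57 (1994), 60–75.

[We] P. J. Webb, *Subgroup complexes*, Proc. Sympos. Pure Math. 47 (1987), 349–365.
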